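\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remk}[thm]{Remark}

\newcommand{\SK}{\mathrm{SK}}
\newcommand{\SKbar}{\overline{\mathrm{SK}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\lc}{\operatorname{lc}}

\title[Higher signatures as cut and paste invariants]{Higher signatures of cubulated hyperbolic groups as cut and paste invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cutting and pasting preserves the signature of a manifold, but in general not its higher signatures. We prove that if $G$ is a cubulated hyperbolic group, then all higher signatures of even-dimensional manifolds over $BG$ are cut and paste invariants, and extend additively to manifolds with boundary. This determines the cobordism cut and paste groups $\SKbar_m(BG)$ rationally. The proof also shows that a closed aspherical $2n$-manifold with cubulated hyperbolic fundamental group has positive $n$th $L^2$-Betti number, and so does not virtually fibre over the circle.
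\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Karras, Kreck, Neumann and Ossa \cite{KKNO} studied the invariants of a closed oriented manifold that survive when it is cut along a hypersurface and reassembled. Only the Euler characteristic and the signature do. If cobordism is imposed as a second relation, the resulting group $\SKbar_m$ is detected by the signature alone. Hoekzema, Rovi and Semikina \cite{HRS}, building on \cite{HMMRS}, defined a version $\SKbar{}^\partial_m$ for manifolds with boundary and realised it as $\pi_0$ of a spectrum; see \cite{MRS} for related spectra. Their description of this group rests on the fact that the signature extends additively to manifolds with boundary.

The theory of \cite{KKNO} was set up for singular manifolds $f\colon M\to X$, and here the basic problem of finding all invariants is open. The groups $\SKbar_m(X)$ vanish for odd $m$, and $\SKbar_2(X)$ is the quotient of $H_2(X)$ by the classes of tori \cite{Neumann,Quinn}. For even $m\geq6$ they are governed by Quinn's obstruction to open book decompositions \cite{Quinn,RanickiKnot}. This lies in an asymmetric Witt group of $\Z[\pi_1X]$, which has been computed for very few fundamental groups.

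Rationally, and for $X=BG$, the problem is to decide which of the higher signatures
\[
\sigma_x(M,f)=\langle L(M)\cup f^*x,[M]\rangle,\qquad x\in H^*(G;\Q),
\]
are cut and paste invariants. This question was raised by Lott \cite{Lott}; see \cite{LP} for a survey. Some are not, as the torus shows for $G=\Z^2$. There are two kinds of positive results. First, signatures twisted by flat, possibly indefinite, hermitian bundles are cut and paste invariants, and they are higher signatures for certain characteristic classes $x$ \cite{AtiyahFibre,Lusztig,GromovPos}. Second, Leichtnam, Lott and Piazza \cite{LLP} and Leichtnam, L\"uck and Kreck \cite{LLK} proved invariance for cuts along hypersurfaces that satisfy a spectral gap condition or an algebraic analogue of it.

We answer the question, for all classes and all hypersurfaces, when $G$ is a \emph{cubulated hyperbolic group}. By this we mean a word hyperbolic group that acts properly and cocompactly on a CAT(0) cube complex. Examples are the fundamental groups of closed hyperbolic $3$-manifolds \cite{BW}, finitely presented $C'(1/6)$ groups \cite{Wise}, and the fundamental groups of the closed negatively curved manifolds obtained by strict hyperbolisation \cite{LR}.

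\begin{introthm}\label{thm1}
Let $G$ be a cubulated hyperbolic group and let $m$ be even. Every higher signature of closed $m$-manifolds over $BG$ is a cut and paste invariant, and $[M,f]\mapsto f_*(L(M)\cap[M])$ defines an isomorphism
\[
\SKbar_m(BG)\otimes\Q\;\cong\;\bigoplus_{j\geq0}H_{m-4j}(G;\Q).
\]
Moreover, each $\sigma_x$ extends to a homomorphism $\SKbar{}^\partial_m(BG)\to\Q$ which is additive under gluing along boundary components.
\end{introthm}

For $m\leq4$ the invariance can be deduced, for all hyperbolic groups, from the vanishing of the simplicial volume of mapping tori \cite{BN,Mineyev}. That argument stops at $m=6$, where a product of two fibred hyperbolic $3$-manifolds is a mapping torus of positive simplicial volume.

Our proof shows that the higher signatures can be read off from the intersection form on $L^2$-homology. In particular this homology cannot vanish unless they do.

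\begin{introthm}\label{thm2}
Let $G$ be a cubulated hyperbolic group, and let $(M,f)$ be a closed $2n$-manifold over $BG$ with a nonzero higher signature. Then the associated $G$-cover $\widehat M$ satisfies $b_n^{(2)}(\widehat M;G)>0$, and $M$ is neither a mapping torus nor an open book.

In particular, if $M$ is a closed aspherical $2n$-manifold whose fundamental group is cubulated hyperbolic, then
\[
b_n^{(2)}(\widetilde M)>0,
\]
and no mapping torus or open book maps to $M$ with nonzero degree.
\end{introthm}

For a closed negatively curved $2n$-manifold, the Singer conjecture in the form \cite[Conjecture 11.1]{Lueck} predicts that $b_i^{(2)}=0$ for $i\neq n$ and that $b_n^{(2)}>0$. Both statements are known for locally symmetric, K\"ahler and sufficiently pinched manifolds \cite[Chapter 11]{Lueck}, and twisted signatures give positivity in some further cases \cite{GromovPos}. Theorem \ref{thm2} proves the second statement whenever the fundamental group is cubulated. We do not address the first, nor hyperbolic groups that are not cubulated.

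The same method shows that twisted signatures do not account for all rational cobordism cut and paste invariants. We know of no earlier example of this in dimension at least six; for surfaces compare \cite{BG}.

\begin{introthm}\label{thm3}
For every even $m\geq2$ there are a finitely generated torsion-free nilpotent group $G$ and a closed $m$-manifold over $BG$ which has infinite order in $\SKbar_m(BG)$, although its signature twisted by any representation $G\to U(p,q)$ is zero.
\end{introthm}

The invariant behind these theorems is the Witt class $w(M)$ of the intersection form over the Linnell skew field $\D(G)$, which is available after passing to a subgroup of finite index. It is a cut and paste invariant by Novikov additivity. We show that it determines the higher signatures in three steps.
\begin{enumerate}
\item Let $Q=G/N$ be a torsion-free nilpotent quotient. If abelian subgroups of $G$ have cyclic image in $Q$, then the crossed product $\Lambda=\D(N)*Q$ is hereditary, however large $Q$ is. This is the main point. A failure of heredity gives a module that is isomorphic to one of its conjugates, and from its Newton polygon we extract two commuting elements of $G$.
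\item Since $\Lambda$ is hereditary, its even $L$-groups inject into those of $\D(G)$. Since it is graded by $Q$, they detect the higher signatures that come from $Q$.
\item Every rational cohomology class of a cubulated hyperbolic group comes from a nilpotent quotient of a subgroup of finite index.
\end{enumerate}
Witt classes over skew fields of fractions and partial localisations like $\Lambda$ were used in knot theory by Cochran, Orr and Teichner \cite{COT}, and Newton polytopes over Malcev--Neumann series by Kielak \cite{Kielak}. Step (1) is modelled on the computation of the global dimension of quantum tori by McConnell and Pettit \cite{MP} and Brookes \cite{Brookes}. Step (3) is a unipotent version of the proof that right-angled Artin groups are good in the sense of Serre \cite{Lorensen}.

The paper has the following structure. Section \ref{secSK} recalls the cut and paste groups of singular manifolds and defines the Witt class. Steps (1), (2) and (3) occupy Sections \ref{secHer}, \ref{secRec} and \ref{secNil}. In Section \ref{secProofs} we deduce Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}.

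\subsection*{Conventions}
Manifolds are compact, smooth and oriented, and need not be connected. Modules are left modules. For an abelian group $A$ we write $A_\Q=A\otimes\Q$. An ordered group is a group with a total order invariant under multiplication on both sides.

\section{Cobordism cut and paste groups of singular manifolds}\label{secSK}

\subsection{The groups $\SKbar_m(X)$ and higher signatures}\label{secClassical}

Two singular manifolds $(M_1\cup_\phi M_2,f)$ and $(M_1\cup_\psi M_2,g)$ in a space $X$ differ by a \emph{cut and paste operation} if $f|M_i\simeq g|M_i$ for $i=1,2$. Here $\phi$ and $\psi$ are orientation reversing diffeomorphisms from one union of boundary components of $M_1$ to one of $M_2$. The group $\SKbar_m(X)$ is the quotient of the oriented bordism group $\Omega_m(X)$ by this relation.

As in \cite{HRS}, a cobordism between manifolds with boundary has \emph{trivial boundary} if the induced cobordism between their boundaries is diffeomorphic to a cylinder. We let $\SKbar{}^\partial_m(X)$ be the Grothendieck group of singular $m$-manifolds with boundary, modulo cut and paste operations and trivial boundary cobordism over $X$.

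The higher signatures are the components of the map
\[
\ell\colon\Omega_m(X)_\Q\longrightarrow\bigoplus_{j\geq0}H_{m-4j}(X;\Q),\qquad[M,f]\longmapsto f_*(L(M)\cap[M]).
\]
Rational framed bordism is rational homology. We can therefore choose closed stably parallelisable singular manifolds $Y_a$ in $X$, of dimensions $|a|$, whose fundamental classes $y_a$ form a basis of $H_*(X;\Q)$. We call this a \emph{framed basis}. For any space $X'$, every element of $\Omega_m(X'\times X)_\Q$ is uniquely a finite sum $\sum_a\beta_a\times[Y_a]$ with $\beta_a\in\Omega_{m-|a|}(X')_\Q$. Since $L(Y_a)=1$, we have
\begin{equation}\label{eqbasis}
(\mathrm{pr}_X)_*\,\ell\Big(\sum_a\beta_a\times[Y_a]\Big)=\sum_a\sigma(\beta_a)\,y_a,
\end{equation}
where the signature $\sigma$ is zero in dimensions not divisible by four.

\begin{lemma}\label{lemupper}
The map $\ell$ is surjective, and its kernel maps to zero in $\SKbar_m(X)_\Q$.
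\end{lemma}

\begin{proof}
Apply \eqref{eqbasis} with $X'$ a point. The manifolds $\mathbb{CP}^{2j}\times Y_a$ give surjectivity. If $\sum\beta_a\times[Y_a]$ lies in the kernel, then each $\beta_a$ has signature zero, so it vanishes in $(\SKbar_*)_\Q$ by \cite[Theorem 1.3]{KKNO}. Taking the product with $Y_a$ preserves cobordisms and cut and paste operations.
\end{proof}

\subsection{The Witt class}

For a $\Q$-algebra with involution $S$ we write $L_m(S)$ for its projective $L$-groups \cite{RanickiATS}. The symmetric and quadratic groups agree, and $L_{2n}(S)$ is the Witt group of nonsingular $(-1)^n$-hermitian forms on finitely generated projective modules.

Let $D$ be a skew field with involution and $\Q G\to D$ a homomorphism of rings with involution, where $g^*=g^{-1}$. A possibly degenerate $(-1)^n$-hermitian form on a finite-dimensional $D$-vector space has a class in $L_{2n}(D)$, namely that of its quotient by the radical.

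\begin{definition}
The \emph{Witt class} $w(M)\in L_{2n}(D)$ of a $2n$-manifold over $BG$, possibly with boundary, is the class of the intersection form on $H_n(M;D)$.
\end{definition}

The following is Novikov additivity, with its usual proof.

\begin{lemma}\label{lemadd}
If $M=M_1\cup_\Sigma M_2$ is glued along a union $\Sigma$ of boundary components, then $w(M)=w(M_1)+w(M_2)$. The Witt class defines homomorphisms on $\SKbar_{2n}(BG)$ and $\SKbar{}^\partial_{2n}(BG)$, and it vanishes on mapping tori and open books.
\end{lemma}

\begin{proof}
Let $I\subseteq H_n(M;D)$ be the image of $H_n(\Sigma;D)$. The form vanishes on $I$, so $w(M)$ is the class of its restriction to $I^\perp$. Indeed, after dividing by the radical this is the usual reduction along a sublagrangian. By Poincar\'e duality for the closed manifold $\Sigma$, the space $I^\perp$ is the kernel of the Mayer--Vietoris boundary map to $H_{n-1}(\Sigma;D)$. It is therefore the image of the orthogonal sum $H_n(M_1;D)\oplus H_n(M_2;D)$. A surjection that preserves forms preserves their classes, which proves additivity.

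The Witt class of a boundary $\partial W$ is zero, since the kernel of $H_n(\partial W;D)\to H_n(W;D)$ is a lagrangian. The intersection form of a product $F\times[0,1]$ is zero, since two cycles can be moved to different levels. Applying additivity to the boundary of a trivial boundary cobordism shows that its two ends have the same Witt class. Finally, a mapping torus or an open book is the union of two products $F\times[0,1]$ along their boundaries, where $F$ is the fibre or the page.
\end{proof}

\subsection{The Linnell skew field}\label{secLinnell}

From here to the end of Section \ref{secRec}, $G$ is a finitely generated, residually torsion-free nilpotent group.

Such a group embeds in a countable product of torsion-free nilpotent groups. Each factor embeds in its Malcev completion, which is divisible and can be ordered. Ordering the product lexicographically, we obtain a divisible ordered group $\Gamma\supseteq G$, which we fix. For $i\geq1$, the map $g\mapsto g^i$ is an increasing bijection of $\Gamma$.

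For a commutative domain $A$, the Malcev--Neumann ring $A((\Gamma))$ consists of the formal sums $\sum a_hh$ with $a_h\in A$ and well-ordered support in $\Gamma$. It is a skew field if $A$ is a field. For a nonzero series $e$, let $v(e)\in\Gamma$ be the least element of its support and $\lc(e)\in A$ the corresponding coefficient. Both are multiplicative. We put $v(0)=\infty$.

Let $\D(G)$ be the division closure of $\Q G$ in the algebra of operators affiliated to the group von Neumann algebra. It is closed under taking adjoints. We use the following known facts.
\begin{enumerate}
\item[(D1)] $\D(G)$ is a skew field \cite{JL}. For a manifold $M$ over $BG$ with $G$-cover $\widehat M$, the number $b_i^{(2)}(\widehat M;G)$ is the dimension of $H_i(M;\D(G))$ \cite[Chapter 10]{Lueck}.
\item[(D2)] The identity of $\Q G$ extends to an embedding $\D(G)\subseteq\Q((G))$. Indeed, $\D(G)$ is Hughes-free \cite{JL}, so is the skew subfield of $\Q((G))$ generated by $G$, and Hughes-free skew fields of fractions are unique \cite{Hughes}.
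\item[(D3)] The $L^2$-signature is a homomorphism $L_{4j}(\D(G))\to\R$, and for closed $M$ it takes $w(M)$ to $\sigma(M)$. This is Atiyah's $L^2$-signature theorem; see \cite[Section 5]{COT} and \cite{LS}.
\end{enumerate}
From now on $w$ is the Witt class over $\D(G)$.

\section{Hereditary crossed products}\label{secHer}

For a subgroup $H\leq G$ let $\D(H)$ be the skew subfield of $\D(G)$ generated by $H$. It is closed under the involution, and its elements are series supported in $H$. If $N$ is normal in $G$, then $G$ normalises $\D(N)$, and
\[
\Lambda(N)=\bigoplus_{gN\in G/N}\D(N)\,g\;\subseteq\;\D(G)
\]
is a subring closed under the involution. The sum is direct because its terms are supported in different cosets.

Suppose that $G/N$ is torsion-free nilpotent. Then $\Lambda(N)$ is an iterated skew Laurent extension of a skew field, so it is a left and right Noetherian domain. Its Ore skew field of fractions is $\D(G)$, since it contains $\Q G$. Our aim in this section is the following.

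\begin{thm}\label{thmher}
Suppose that $G/N$ is torsion-free nilpotent and that every abelian subgroup of $G$ has cyclic image in $G/N$. Then $\Lambda(N)$ is hereditary.
\end{thm}

\subsection{Leading terms}\label{secLeading}

Let $N\leq N_1$ be normal subgroups of $G$ such that $N_1/N$ is infinite cyclic and central in $G/N$. Choose a surjection $\deg\colon N_1\to\Z$ with kernel $N$. It is invariant under conjugation by $G$. Put
\[
R=\bigoplus_{i\in\Z}R_i,\qquad R_i=\D(N)\,g\ \text{ for any $g\in N_1$ of degree $i$}.
\]
This is a skew Laurent polynomial ring over $\D(N)$, hence a principal ideal domain. Its units are the nonzero homogeneous elements, and $G$ acts on it by conjugation, preserving degrees.

We construct a family of $R$-modules with which to test elements of $R$. Fix $\xi\in\Gamma$ and let $A=\Q[\lambda^{\pm1}]$. For $t\in G$ put
\[
O_t=\{\,t\,g\,\xi^{-\deg g}: g\in N_1\}\subseteq\Gamma,
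\]
and let $E_t\subseteq A((\Gamma))$ consist of the series supported in $O_t$. The group $N_1$ acts on $\Gamma$ by the increasing bijections $h\mapsto gh\xi^{-\deg g}$. Since the degree is conjugation invariant, $O_t$ is the orbit of $t$. Hence $E_t$ is an $R$-module under
\[
c\cdot e=\lambda^i\,c\,e\,\xi^{-i}\qquad(c\in R_i,\ e\in E_t).
\]
Left multiplication by $t$ is an additive bijection $E_1\to E_t$, and
\begin{equation}\label{eqsemi}
t\,(c\cdot e)=(tct^{-1})\cdot(te)\qquad(c\in R,\ e\in E_1).
\end{equation}

Now let $P=\sum_{i\in I}c_i$, where $I\subseteq\Z$ is finite and nonempty and $0\neq c_i\in R_i$. Put $g_i=v(c_i)$. This is an element of $N_1$ of degree $i$.

\begin{definition}
We say that $P$ has a \emph{tie} at $h\in\Gamma$ if the minimum
\[
\phi(h)=\min_{i\in I}\,g_ih\xi^{-i}
\]
is attained for more than one $i$.
\end{definition}

\begin{lemma}\label{lemtie}
We have $P\cdot E_t=E_t$ if and only if $P$ has no tie in $O_t$.
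\end{lemma}

\begin{proof}
The map $\phi$ is an increasing bijection of $O_t$, with inverse $h\mapsto\max_ig_i^{-1}h\xi^i$. For $h\in O_t$ let $p_h\in A$ be the sum of the terms $\lc(c_i)\lambda^i$ over those $i$ for which $g_ih\xi^{-i}=\phi(h)$. It is nonzero, and it is a unit exactly when there is no tie at $h$. For $0\neq e\in E_t$ we get
\begin{equation}\label{eqlead}
v(P\cdot e)=\phi(v(e)),\qquad\lc(P\cdot e)=p_{v(e)}\lc(e).
\end{equation}
If there is a tie at $h$, it follows that the monomial $\phi(h)$, with coefficient $1$, is not in $P\cdot E_t$.

Suppose there are no ties, and let $z\in E_t$. By transfinite recursion we choose strictly increasing elements $h_\beta\in O_t$ and coefficients $a_\beta\in A$ such that the series $e_\alpha=\sum_{\beta<\alpha}a_\beta h_\beta$ satisfy
\[
v(z-P\cdot e_{\beta+1})>\phi(h_\beta).
\]
Assume this is done for all $\beta<\alpha$, and put $r=z-P\cdot e_\alpha$. For each $\beta<\alpha$,
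\[
r=(z-P\cdot e_{\beta+1})-P\cdot(e_\alpha-e_{\beta+1}),
\]
so $v(r)>\phi(h_\beta)$ by \eqref{eqlead}. If $r\neq0$, we can therefore continue with $h_\alpha=\phi^{-1}(v(r))$ and $a_\alpha=\lc(r)/p_{h_\alpha}$. The $h_\alpha$ are distinct elements of a set, so the recursion stops, and at that point $z=P\cdot e_\alpha$.
\end{proof}

\subsection{Commuting elements from invariant modules}

For an $R$-module $V$ and $t\in G$, let ${}^tV$ be the module obtained by letting $c\in R$ act on $V$ as $t^{-1}ct$.

\begin{prop}\label{propcomm}
Let $V$ be a simple $R$-module and suppose that ${}^tV\cong V$. Then for some $k\neq0$ an element of $t^kN_1$ commutes with an element of $N_1\smallsetminus N$.
\end{prop}

\begin{proof}
Write $V=R/RP$. The element $P$ is neither zero nor a unit. After multiplying it on the left by a unit we have $P=\sum_{i\in I}c_i$ as above, with $|I|\geq2$ and $\min I=0$. We use the modules of Section \ref{secLeading} for
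\[
\xi=\min_{i\in I,\ i>0}\,(g_0^{-1}g_i)^{1/i}\;\in\;\Gamma .
\]
Then $g_i\xi^{-i}\geq g_0$ for all $i\in I$, with equality for $i=0$ and for some $i>0$. So $P$ has a tie at $1\in O_1$.

For any $R$-module $E$ we have $\Ext^1_R(V,E)\cong E/P\cdot E$. Thus $\Ext^1_R(V,E_1)\neq0$ by Lemma \ref{lemtie}. Equation \eqref{eqsemi} says that $E_{t^k}\cong{}^{t^k}E_1$. Hence for every $k\in\Z$ there are isomorphisms of abelian groups
\[
\Ext^1_R(V,E_{t^k})\cong\Ext^1_R({}^{t^k}V,{}^{t^k}E_1)\cong\Ext^1_R(V,E_1)\neq0 .
\]
By Lemma \ref{lemtie} again, $P$ has a tie at some $h_k\in O_{t^k}$. That is, $g_ih_k\xi^{-i}=g_jh_k\xi^{-j}$ for some $i<j$ in $I$. The element $h_k$ is the product of some $y_k\in t^kN_1$ and a power of $\xi$, so
\[
g_i^{-1}g_j=h_k\,\xi^{j-i}h_k^{-1}=y_k\,\xi^{j-i}y_k^{-1}.
\]
As $I$ is finite, the same pair $i<j$ occurs for two different integers $k$ and $k'$. Then $y_ky_{k'}^{-1}\in t^{k-k'}N_1$ commutes with $g_i^{-1}g_j$, which is an element of $N_1$ of nonzero degree.
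\end{proof}

\subsection{Proof of Theorem \ref{thmher}}

For a Noetherian ring the global and weak dimensions agree. So it suffices to show that every module over $\Lambda=\Lambda(N)$ has flat dimension at most one. We induct on the Hirsch length of $G/N$. If $N=G$, then $\Lambda$ is a skew field.

Otherwise choose $N_1\geq N$ such that $N_1/N$ is an infinite cyclic direct summand of the centre of $G/N$. Then $G/N_1$ is torsion-free nilpotent, and abelian subgroups of $G$ have cyclic image in it. So $\Lambda_1=\Lambda(N_1)$ is hereditary by induction. Let $R$ be as in Section \ref{secLeading}. Its skew field of fractions is $\D(N_1)$, and
\[
\Lambda=\bigoplus_{tN_1}tR=\bigoplus_{tN_1}Rt,\qquad\Lambda_1=\bigoplus_{tN_1}t\,\D(N_1)=\bigoplus_{tN_1}\D(N_1)\,t .
\]
Taking common denominators shows that $\Lambda_1$ is the two-sided Ore localisation of $\Lambda$ at $R\smallsetminus\{0\}$. It is therefore flat over $\Lambda$, and every $\Lambda_1$-module has flat dimension at most one over $\Lambda$.

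Let $V=R/RP$ be a simple $R$-module. We claim that ${}^tV\not\cong V$ for $t\notin N_1$. Otherwise Proposition \ref{propcomm} gives commuting elements $y\in t^kN_1$ and $g\in N_1\smallsetminus N$ with $k\neq0$. The element $y$ has infinite order modulo $N_1$, so the images of $y$ and $g$ generate a copy of $\Z^2$ in $G/N$, contrary to the hypothesis.

It follows that
\[
\Lambda\otimes_RV=\bigoplus_{tN_1}t\otimes V
\]
is a sum of pairwise non-isomorphic simple $R$-modules $t\otimes V\cong{}^tV$. Every $R$-submodule is a sum of some of these, and $G$ permutes them transitively. Hence $\Lambda\otimes_RV$ is a simple $\Lambda$-module. It is isomorphic to $\Lambda/\Lambda P$, so it has flat dimension at most one.

Call a $\Lambda$-module \emph{$R$-torsion} if each of its elements is killed by a nonzero element of $R$. A nonzero $R$-torsion module $T$ contains a simple $R$-module $V$, because its cyclic $R$-submodules have finite dimension over $\D(N)$. The induced map $\Lambda\otimes_RV\to T$ is nonzero, hence injective. Since $\Lambda$ is Noetherian, repeating this shows that a finitely generated $R$-torsion $\Lambda$-module has a finite filtration with quotients of the form $\Lambda\otimes_RV$. Passing to directed unions, every $R$-torsion $\Lambda$-module has flat dimension at most one.

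Finally, any $\Lambda$-module $B$ fits into an exact sequence
\[
0\longrightarrow T\longrightarrow B\longrightarrow\Lambda_1\otimes_\Lambda B\longrightarrow T'\longrightarrow0
\]
in which $T$ and $T'$ are $R$-torsion. The module $B/T$ is the kernel of a surjection between modules of flat dimension at most one, so it has flat dimension at most one. The same then holds for $B$. \qed

\section{Recovering higher signatures from the Witt class}\label{secRec}

We first record that the familiar injectivity of Witt groups for Dedekind domains does not need commutativity.

\begin{lemma}\label{leminj}
Let $\Lambda$ be a $\Q$-algebra with involution which is a hereditary Noetherian domain, and let $D$ be its skew field of fractions. Then $L_{2n}(\Lambda)\to L_{2n}(D)$ is injective.
\end{lemma}

\begin{proof}
Consider a nonsingular form on a finitely generated projective module $B$ whose class vanishes over $D$. By Witt cancellation there is a subspace $W=W^\perp$ of $D\otimes_\Lambda B$. Put $K=W\cap B$. It spans $W$, so its orthogonal complement in $B$ is $W^\perp\cap B=K$. The module $B/K$ is a finitely generated submodule of a $D$-vector space, so it embeds in a free $\Lambda$-module by clearing denominators. Hence it is projective. Thus $K$ is a direct summand, and so a lagrangian.
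\end{proof}

We need two results from algebraic surgery. The first is that the symmetric signature
\[
\sigma^*\colon\Omega_m(BG)\longrightarrow L_m(\Q G)
\]
is natural in the group and satisfies $\sigma^*(M\times Y)=\sigma^*(M)\otimes\sigma^*(Y)$ \cite{RanickiATS}. Over a skew field an algebraic Poincar\'e complex of even dimension is cobordant to the form on its middle homology. So for even $m$ the image of $\sigma^*(M)$ in $L_m(\D(G))$ is $w(M)$. We denote this image by $w(M)$ for odd $m$ as well.

The second is the Farrell--Jones conjecture for a finitely generated torsion-free nilpotent group $Q$. For every ring with involution $S$, the assembly map
\[
H_m(BQ;\mathbf L^{\langle-\infty\rangle}(S))\longrightarrow L_m^{\langle-\infty\rangle}(S[Q])
\]
is an isomorphism \cite{BFL}; for these groups the result goes back to the splitting theorem for twisted Laurent extensions \cite{RanickiIII}. Rationally the decorations play no role. Moreover, assembly is compatible with products, and it sends the $L$-theory fundamental class of a closed manifold to its symmetric signature \cite[\S16 and Appendix B]{RanickiBlue}. Therefore, for a $\Q$-algebra with involution $S$ and a framed basis $(Y_a)$ of $BQ$, we have an isomorphism
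\begin{equation}\label{eqkunneth}
\bigoplus_aL_{m-|a|}(S)_\Q\;\xrightarrow{\ \cong\ }\;L_m(S[Q])_\Q,\qquad(b_a)\longmapsto\sum_ab_a\otimes\sigma^*(Y_a).
\end{equation}

\begin{thm}\label{thmmain}
Let $G$ be finitely generated and residually torsion-free nilpotent. Let $\pi\colon G\to Q$ be a surjection onto a torsion-free nilpotent group under which every abelian subgroup has cyclic image. If $\beta\in\Omega_{2n}(BG)_\Q$ satisfies $w(\beta)=0$ in $L_{2n}(\D(G))_\Q$, then
\[
\sigma_{\pi^*x}(\beta)=0\qquad\text{for all }x\in H^*(Q;\Q).
\]
\end{thm}

\begin{proof}
Put $N=\ker\pi$ and $\Lambda=\Lambda(N)$. By Theorem \ref{thmher} and Lemma \ref{leminj}, the image of $\sigma^*(\beta)$ in $L_{2n}(\Lambda)_\Q$ is zero.

The $Q$-grading of $\Lambda$ gives a homomorphism of rings with involution to an untwisted group ring,
\[
\Delta\colon\Lambda\longrightarrow\D(G)\otimes\Q Q=\D(G)[Q],\qquad\Delta(c)=c\otimes\pi(g)\ \text{ for }c\in\D(N)\,g .
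\]
Its restriction to $\Q G$ is the map $\Q G\to\Q[G\times Q]$ induced by $(\mathrm{id},\pi)$, followed by the inclusion in $\D(G)[Q]$. Choose a framed basis $(Y_a)$ of $BQ$ and write
\[
(\mathrm{id},\pi)_*\beta=\sum_a\beta_a\times[Y_a],\qquad\beta_a\in\Omega_{2n-|a|}(BG)_\Q .
\]
Naturality and the product formula give
\[
0=\Delta_*\sigma^*(\beta)=\sum_aw(\beta_a)\otimes\sigma^*(Y_a)\quad\text{in }L_{2n}(\D(G)[Q])_\Q .
\]
By \eqref{eqkunneth} every $w(\beta_a)$ is zero. By (D3) every $\sigma(\beta_a)$ is then zero. Equation \eqref{eqbasis} now gives $\pi_*\ell(\beta)=0$, which is the claim.
\end{proof}

\section{Cohomology classes from nilpotent quotients}\label{secNil}

\begin{definition}
A finite-dimensional rational representation $V$ of a group is \emph{virtually unipotent} if some subgroup of finite index preserves a filtration of $V$ and acts trivially on the filtration quotients.
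\end{definition}

This property passes to subquotients, extensions, duals, tensor products and pullbacks along homomorphisms. The image of the group in $GL(V)$ is virtually nilpotent.

\begin{lemma}\label{lemefface}
Let $A$ be a finitely generated right-angled Artin group, $V$ a virtually unipotent representation, and $x\in H^j(A;V)$ with $j\geq1$. There are a virtually unipotent representation $U$ and a nonzero invariant vector $u\in U$ such that $x\otimes u=0$ in $H^j(A;V\otimes U)$.
\end{lemma}

\begin{proof}
If $j=1$, then $x\in\Ext^1_{\Q A}(V^*,\Q)$ classifies an extension $0\to\Q u\to U\to V^*\to0$. The class of an extension vanishes in $\Ext^1_{\Q A}(V^*,U)=H^1(A;V\otimes U)$, as required.

For $j\geq2$ we induct on the number of standard generators, the trivial group being clear. Choose a generator $s$. Let $A_1$ be the subgroup generated by the other generators, and $C$ the subgroup generated by those among them that commute with $s$. Both are smaller right-angled Artin groups, and both are retracts of $A$. The group $A$ is an HNN extension of $A_1$ along $C$, so there is an exact sequence
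\[
H^{j-1}(C;V)\xrightarrow{\ \delta\ }H^j(A;V)\longrightarrow H^j(A_1;V),
\]
natural in $V$. Choose $(U_1,u_1)$ for the restriction of $x$ to $A_1$, and let $A$ act on $U_1$ through the retraction onto $A_1$. Then $x\otimes u_1=\delta y$ for some $y\in H^{j-1}(C;V\otimes U_1)$. Since $j-1\geq1$, we can choose $(U_2,u_2)$ for $y$, and we let $A$ act on $U_2$ through the retraction onto $C$. Then $x\otimes u_1\otimes u_2=\delta(y\otimes u_2)=0$.
\end{proof}

\begin{lemma}\label{leminflate}
For $A$ and $V$ as above, every $x\in H^j(A;V)$ is pulled back from a virtually nilpotent quotient of $A$ through which the action on $V$ factors.
\end{lemma}

\begin{proof}
We induct on $j$. For $j=0$ take the image of $A$ in $GL(V)$. For $j\geq1$, Lemma \ref{lemefface} gives an exact sequence
\[
0\longrightarrow V\longrightarrow V\otimes U\longrightarrow V'\longrightarrow0
\]
of virtually unipotent representations such that $x$ is the image of some $x'\in H^{j-1}(A;V')$ under the connecting map. By induction $x'$ is pulled back from a virtually nilpotent quotient $\bar A$. The image of $A$ in $\bar A\times GL(V\otimes U)$ is again virtually nilpotent. Both $x'$ and the exact sequence are pulled back from it, and hence so is $x$.
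\end{proof}

\begin{prop}\label{propnil}
Let $G$ be a cubulated hyperbolic group and $x\in H^j(G;\Q)$. There are a residually torsion-free nilpotent subgroup $G'\leq G$ of finite index and a surjection $\pi\colon G'\to Q$ onto a torsion-free nilpotent group such that $x|_{G'}\in\pi^*H^j(Q;\Q)$.
\end{prop}

\begin{proof}
By Agol's theorem \cite{Agol}, $G$ is virtually the fundamental group of a compact special cube complex. By Haglund and Wise \cite{HW}, it therefore has a subgroup $G_0$ of finite index which is a retract of a finite index subgroup $B$ of a finitely generated right-angled Artin group $A$. The group $A$ is residually torsion-free nilpotent \cite{DK}, and so are its subgroups.

Use the retraction to extend $x|_{G_0}$ to a class $x_B\in H^j(B;\Q)$. Let $V$ be the space of functions $A/B\to\Q$. By Shapiro's lemma, $x_B$ is obtained from a class in $H^j(A;V)$ by restricting to $B$ and evaluating at the trivial coset. By Lemma \ref{leminflate} that class is pulled back from a virtually nilpotent quotient $\bar A$. So $x|_{G_0}$ is pulled back from the image of $G_0$ in $\bar A$. This image is finitely generated and virtually nilpotent, so it has a torsion-free nilpotent subgroup $Q$ of finite index. Let $G'\leq G_0$ be the preimage of $Q$.
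\end{proof}

\section{Invariants over hyperbolic and nilpotent groups}\label{secProofs}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $x\in H^j(G;\Q)$, choose $\pi\colon G'\to Q$ as in Proposition \ref{propnil}, and put $d=[G:G']$. The group $G'$ is torsion-free and hyperbolic, so its abelian subgroups are cyclic. By Theorem \ref{thmmain}, the higher signature of $x|_{G'}$ vanishes on the kernel of
\[
w\colon\Omega_m(BG')_\Q\longrightarrow L_m(\D(G'))_\Q .
\]
It is therefore equal to $\theta\circ w$ for some linear map $\theta\colon L_m(\D(G'))_\Q\to\Q$.

For an $m$-manifold $M$ over $BG$, let $M'$ be the induced $d$-fold cover, which is a manifold over $BG'$. If $M$ is closed, then
\begin{equation}\label{eqformula}
\sigma_x(M)=\tfrac1d\,\sigma_{x|G'}(M')=\tfrac1d\,\theta(w(M')).
\end{equation}
The right-hand side makes sense when $M$ has boundary. Decompositions and trivial boundary cobordisms lift to finite covers. So by Lemma \ref{lemadd} it is additive under gluing and defines a homomorphism on $\SKbar{}^\partial_m(BG)$. In particular $\sigma_x$ is a cut and paste invariant.

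As this holds for every $x$, the map $\ell$ factors through $\SKbar_m(BG)_\Q$. The induced map is bijective by Lemma \ref{lemupper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that $\sigma_x(M)\neq0$, where we may take $x$ homogeneous. By \eqref{eqformula} we have $w(M')\neq0$, so $H_n(M';\D(G'))\neq0$. By (D1) and the restriction formula for $L^2$-Betti numbers,
\[
b_n^{(2)}(\widehat M;G)=\tfrac1d\,b_n^{(2)}(\widehat M;G')\geq\tfrac1d>0 .
\]
A finite cover of a mapping torus or an open book is again one, so Lemma \ref{lemadd} shows that $M$ is neither.

If $M$ is aspherical with fundamental group $G$, let $x\in H^{2n}(G;\Q)$ be dual to its fundamental class. For a closed $2n$-manifold $Z$ and a map $f\colon Z\to M$ we have $\sigma_x(Z,f)=\deg f$. Apply the first part to the identity of $M$ and to maps of nonzero degree.
\end{proof}

\begin{remk}
The kernel of $\SK_m(BG)\to\SKbar_m(BG)$ is generated by the sphere \cite[Theorem 1.1]{KKNO}. So for cubulated hyperbolic $G$ and even $m>0$, two closed manifolds have the same class in $\SK_m(BG)_\Q$ if and only if they have the same Euler characteristic and the same higher signatures.
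\end{remk}

\begin{remk}
The proofs used only that $G$ is virtually compact special and does not contain $\Z^2$. Among virtually compact special groups the second condition is sharp. Any $\Z^2$ in such a group is a retract of a subgroup $G'$ of finite index \cite{Minasyan}, and the corresponding torus has a nonzero higher signature over $BG'$ but vanishes in $\SKbar_2(BG')$.
\end{remk}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $Q\cong\Z^r$ and $Z\cong\Z^{2r-3}$ be the groups of integer polynomials in one variable of degree at most $r-1$ and at most $2r-4$ respectively. Use the Wronskian to define a torsion-free nilpotent group $G$ with underlying set $Q\times Z$ and product
\[
(a,z)(b,\tilde z)=(a+b,\ z+\tilde z+ab'-a'b).
\]
These two elements commute only if $a$ and $b$ are linearly dependent. So the projection $\pi\colon G\to Q$ satisfies the hypothesis of Theorem \ref{thmmain}.

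By Nomizu's theorem \cite{Nomizu}, $H^*(G;\Q)$ is the cohomology of the algebra $\bigwedge Q_\Q^*\otimes\bigwedge Z_\Q^*$, with a differential that vanishes on $Q_\Q^*$ and maps $Z_\Q^*$ to $\bigwedge^2Q_\Q^*$. Hence the kernel of $\pi^*$ on $H^m(Q;\Q)=\bigwedge^mQ_\Q^*$ has dimension at most $(2r-3)\binom r{m-2}$. For large $r$ this is less than $\binom rm$, so there is a class $x\in H^m(Q;\Q)$ with $\pi^*x\neq0$. Some member $M$ of a framed basis of $BG$, of dimension $m$, then has $\sigma_{\pi^*x}(M)\neq0$. By Theorem \ref{thmmain} the class $w(M)$ has infinite order, and by Lemma \ref{lemadd} so does $[M]\in\SKbar_m(BG)$.

A representation $G\to U(p,q)$ defines a flat bundle on $BG$, which splits as a sum $E^+\oplus E^-$ of a positive and a negative definite subbundle. Since $L(M)=1$, the twisted signature formula \cite{AtiyahFibre,Lusztig} expresses the twisted signature of $M$ as a multiple of $\langle\mathrm{ch}_{m/2}(E^+-E^-),[M]\rangle$. Characteristic classes of flat $U(p,q)$-bundles are bounded, and an amenable group has no real bounded cohomology in positive degrees \cite{GromovVol}. So this number is zero.
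\end{proof}

\end{document}
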